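\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\let\eps\varepsilon
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Lw}{{\cal L}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{Global classical solutions of the Derrida--Lebowitz--Speer--Spohn
equation and a related fourth-order inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The Derrida--Lebowitz--Speer--Spohn equation is considered on the
$d$-dimensional torus, for arbitrary non-negative integrable initial data.
For $d\le3$ its solution is shown to be classical at all positive times,
including at points where the density vanishes. For $d\le7$ the solution is
bounded, continuous, smooth where it is positive, and exponentially convergent
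in every $C^k$ norm. In every dimension its square root enters $H^4$
instantly, with a bound of order $1/t$. The proofs rest on a new inequality,
which says that the two terms of the operator $\Delta^2w-(\Delta w)^2/w$
cannot cancel in $L^2$.
\end{abstract}

{\small\bigskip\noindent{\bf AMS Classification.} 35K35, 35K55, 35B65, 35A23, 35B40.}


\section{Introduction}

Our subject is the regularity of non-negative solutions of the
Derrida--Lebowitz--Speer--Spohn (DLSS) equation
\begin{equation}\label{equ}
  u_t+\sum_{i,j=1}^d\partial^2_{ij}\big(u\,\partial^2_{ij}\log u\big)=0,
  \quad u(\cdot,0)=u_0\ge0\quad\mbox{in }\T^d=\R^d/\mathbb{Z}^d.
\end{equation}
We assume only that $u_0$ is integrable, and we normalize $\int u_0\,dx=1$.
Other masses and periods are obtained by scaling.

Much of the structure of \eqref{equ} appears in the variable $w=\sqrt u$. Set
$$
  V_w=\frac{\Delta w}{w},\qquad A(w)=\Delta^2w-\frac{(\Delta w)^2}{w}.
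$$
For smooth positive functions, direct differentiation gives
\begin{equation}\label{forms}
  \sum_{i,j}\partial^2_{ij}\big(u\,\partial^2_{ij}\log u\big)
  =2\div(w^2\nabla V_w)=2wA(w),
\end{equation}
so that \eqref{equ} becomes
\begin{equation}\label{eqw}
  w_t+A(w)=0,\quad w(\cdot,0)=\sqrt{u_0}.
\end{equation}
If $z$ is another smooth positive function, integration by parts shows that
\begin{equation}\label{pair}
  \int zA(w)\,dx=\int wz\,V_w(V_z-V_w)\,dx.
\end{equation}
In particular $\int wA(w)dx=0$, and $A$ is monotone:
\begin{equation}\label{mono}
  \int\big(A(w)-A(z)\big)(w-z)\,dx=\int wz\,(V_w-V_z)^2dx\ge0.
\end{equation}
Consequently the $L^2$ norm of $A(w)$ does not increase along the flow. It is
not clear that this yields any regularity. The operator is a difference of two
terms, the second one is singular on the vacuum $\{w=0\}$, and they cancel
identically for $w=\cosh(kx_1)$, however large $k$ is.

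Equation \eqref{equ} was derived in \cite{DLSS91} for the fluctuations of an
anchored interface. It is also the purely quantum part of the drift-diffusion
model for semiconductors (see \cite{JuPi00}). Bleher, Lebowitz and Speer
\cite{BLS94} constructed classical solutions on the circle for positive data.
These exist globally if the data are close to a constant, and otherwise as
long as they stay positive. Further small-data results are in \cite{BaGr}.
Whether positivity persists is a well-known open question, and for this reason
the large-data theory has dealt with generalized solutions.

Global weak solutions in one dimension were obtained by J\"ungel and Pinnau
\cite{JuPi00} and, in the periodic case, by Dolbeault, Gentil and J\"ungel
\cite{DGJ06}, who also proved exponential decay of the entropy. The
multidimensional problem was solved in \cite{GST09,JuMa08}. The monotonicity
\eqref{mono} was used for conditional uniqueness in \cite{JuPi00,DGJ06}, and
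then by Fischer \cite{Fis13}, who proved uniqueness for $d\le3$ in the class
$u^{1/2},u^{1/4}\in L^2(0,T;H^2)$.

The closest work is the recent paper of Matthes, Savar\'e and Schlichting
\cite{MSS26}. On convex domains with Neumann conditions, they show that $A$
has a unique maximal monotone extension, which generates a contraction
semigroup in every dimension. For general data its trajectories satisfy
$u^{1/4}\in L^2_{\rm loc}(H^2)$. For data in the domain of the operator they
are strong solutions, with $\Delta^2w$ and $(\Delta w)^2/w$ in $L^1$. As far
as we know, global classical solutions for large data have not been available,
even for $d=1$.

\medskip
We prove three things. The first is the inequality
\begin{equation}\label{main}
  \|\Delta^2w\|_2+\Big\|\frac{(\Delta w)^2}{w}\Big\|_2
  +\|\nabla w^{1/4}\|_8^4\le C\,\|A(w)\|_2
\end{equation}
for smooth positive periodic functions, with $C$ depending only on $d$
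(Theorem \ref{ineq}). Thus the cancellation described above cannot take place
on the whole torus. Earlier inequalities for this operator, such as those in
\cite{GST09,JuMa08,LiXu,MSS26}, control second derivatives of powers of $w$.
Ours controls four derivatives.

The second is a smoothing effect. In every dimension and for every $u_0$,
$$
  \|w_t\|_2+\|\Delta^2w\|_2+\|\nabla w^{1/4}\|_8^4\le\frac Ct
$$
(Theorem \ref{existence}). The bound on $w_t$ is the one familiar from
Hilbertian gradient flows of convex functionals, although $A$ is not a
subdifferential.

The third, and the main result, is that {\em for $d\le3$ the solution of
\eqref{equ} is classical for all $t>0$} (Theorem \ref{classical}). Every
derivative that occurs in \eqref{equ} exists and is continuous on
$\T^d\times(0,\infty)$, and the equation holds at every point. This comes from
the pointwise bounds
$$
  |\partial_t^jD^ku|\le C\,u^{1-\frac{k+4j}{8-d}}
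  \quad\mbox{in }\{u>0,\ t\ge\delta\},
$$
which hold for $d\le7$ with constants independent of $u_0$. They show that a
zero of $u$ has order at least $8-d$, and this exceeds the order of the
equation when $d\le3$. They also give exponential convergence in every $C^k$
norm (Theorem \ref{longtime}).

We do not decide whether a positive solution can reach zero. What we show is
that global classical solvability does not depend on the answer: if a solution
of \cite{BLS94} does touch zero, it continues as a classical solution.

\medskip
Inequality \eqref{main} is established in section \ref{sec-in}. Sections
\ref{sec-ex} and \ref{sec-un} treat existence, with the smoothing effect, and
uniqueness. Section \ref{sec-cl} contains the main result, and section
\ref{sec-lo} the long-time behavior.

Throughout, $\|\cdot\|_p$ is the norm of $L^p(\T^d)$, and constants depend
only on $d$ unless stated otherwise. We often use that the weak derivatives of
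a Sobolev function vanish almost everywhere on its zero set. The quotient
$(\Delta w)^2/w$ is defined to be zero on $\{w=0\}$.


\section{A fourth-order inequality on $\T^d$}\label{sec-in}

We prove a family of inequalities, because large exponents will be needed for
the approximation scheme.

\begin{theorem}\label{ineq}
Let $d\ge1$ and $2\le q<\infty$. There is a constant $C=C(d,q)$ such that
every smooth positive function $w$ on $\T^d$ satisfies
\begin{equation}\label{ineqq}
  \int\left(\Big|\frac{\Delta w}{w}\Big|^{2q}
  +\Big|\frac{\nabla w}{w}\Big|^{4q}\right)w^2dx
  \le C\int\Big|\frac{A(w)}{w}\Big|^qw^2dx.
\end{equation}
In particular, \eqref{main} holds.
\end{theorem}

The proof uses Bochner's identity for $\log w$, as in the gradient estimate of
Cheng and Yau \cite{ChYa75}, but in integrated form. The main point is to test
this identity with powers of $V_w$.

\begin{proof}
Write $\av f=\int fw^2dx$ and
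$$
  \ell=\log w,\quad p=\nabla\ell,\quad Q=|p|^2,\quad\Gamma=|D^2\ell|,\quad
  V=V_w=\Delta\ell+Q,
$$
where $|D^2\ell|$ is the Frobenius norm. Then
\begin{equation}\label{pointw}
  |V-Q|=|\Delta\ell|\le\sqrt d\,\Gamma,\qquad|\nabla Q|\le2Q^{1/2}\Gamma.
\end{equation}
The operator $\Lw f=w^{-2}\div(w^2\nabla f)=\Delta f+2p\cdot\nabla f$
satisfies $\av{g\Lw f}=-\av{\nabla g\cdot\nabla f}$, and
\begin{equation}\label{ident}
  \Lw V=\frac{A(w)}w,\qquad\Lw\ell=V+Q=2V-\Delta\ell,\qquad
  \tfrac12\Lw Q=\Gamma^2+p\cdot\nabla V.
\end{equation}
The first identity is \eqref{forms}. The last one follows from
$\frac12\Delta Q=\Gamma^2+p\cdot\nabla\Delta\ell$ and $\Delta\ell=V-Q$.
With $n=2q\ge4$, we introduce
$$
  N=\av{|V|^n},\quad X=\av{Q^{n-2}\Gamma^2},\quad Y=\av{|V|^{n-2}\Gamma^2},
  \quad Z=\av{|V|^{n-3}|\nabla V|^2}.
$$

{\em Step 1: $N$ controls the gradient.} Test the last identity in
\eqref{ident} with $Q^{n-2}$. Since $\av{Q^{n-2}\Lw Q}\le0$,
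$$
  X\le-\av{Q^{n-2}p\cdot\nabla V}
  =\av{V\big(p\cdot\nabla Q^{n-2}+Q^{n-2}(V+Q)\big)}
  \le C\av{|V|Q^{n-2}(\Gamma+|V|)},
$$
where we used \eqref{pointw}. Young's inequality gives
$X\le C\av{V^2Q^{n-2}}$. Using \eqref{pointw} again, and then H\"older's
inequality,
$$
  \av{Q^n}\le2\av{V^2Q^{n-2}}+2dX\le C\av{V^2Q^{n-2}}
  \le CN^{2/n}\av{Q^n}^{1-2/n}.
$$
Therefore
\begin{equation}\label{step1}
  \av{Q^n}+X\le CN.
\end{equation}
By the Cauchy--Schwarz and H\"older inequalities, it follows that
\begin{equation}\label{err}
  E:=\av{|V|^{n-2}Q^{1/2}|\nabla V|}\le Z^{1/2}\av{|V|^{n-1}Q}^{1/2}
  \le CZ^{1/2}N^{1/2}.
\end{equation}

{\em Step 2: $Z$ controls $N$.} Test the last identity in \eqref{ident} with
$|V|^{n-2}$:
\begin{align*}
  Y&=-\tfrac12\av{\nabla|V|^{n-2}\cdot\nabla Q}-\av{|V|^{n-2}p\cdot\nabla V}\\
  &\le(n-2)\av{|V|^{n-3}|\nabla V|\,Q^{1/2}\Gamma}+E
  \le(n-2)Z^{1/2}\av{|V|^{n-3}Q\,\Gamma^2}^{1/2}+E.
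\end{align*}
As $|V|^{n-3}Q\le|V|^{n-2}+Q^{n-2}$, the last average is at most $X+Y$. Hence,
by \eqref{step1} and \eqref{err},
\begin{equation}\label{step2}
  Y+E\le CZ^{1/2}(N+Y)^{1/2}.
\end{equation}
Next, test the second identity in \eqref{ident} with $|V|^{n-2}V$:
$$
  2N=\av{|V|^{n-2}V\Delta\ell}-(n-1)\av{|V|^{n-2}p\cdot\nabla V}
  \le(dNY)^{1/2}+(n-1)E.
$$
Thus $N\le C(Y+E)$. Together with \eqref{step2} this gives $N+Y\le CZ$.

{\em Step 3: conclusion.} Integration by parts and H\"older's inequality yield
$$
  (n-2)Z=-\av{|V|^{n-3}V\,\Lw V}\le N^{1-1/q}\av{|\Lw V|^q}^{1/q}.
$$
So $N\le C\av{|\Lw V|^q}$, and \eqref{ineqq} follows from \eqref{step1}. For
$q=2$, the left-hand side of \eqref{ineqq} equals
$\|(\Delta w)^2/w\|_2^2+4^8\|\nabla w^{1/4}\|_8^8$. Since
$\Delta^2w=A(w)+(\Delta w)^2/w$, we obtain \eqref{main}.
\end{proof}

\begin{remark}\rm
Inequality \eqref{ineqq} holds with the same constant on a smooth bounded
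convex domain, if $\partial_\nu w=\partial_\nu\Delta w=0$ on the boundary.
Indeed, $p\cdot\nu=\partial_\nu V=0$, and $\partial_\nu Q\le0$ by convexity.
The identity for $\Lw Q$ was tested only with non-negative functions, so the
boundary terms have the favorable sign.
\end{remark}


\section{Existence of solutions}\label{sec-ex}

\begin{theorem}\label{existence}
Let $d\ge1$, and let $u_0\ge0$ satisfy $\int u_0\,dx=1$. There is a
non-negative function
$$
  w\in C^0([0,\infty);L^2(\T^d))\cap W^{1,\infty}_{\rm loc}((0,\infty);L^2(\T^d))
$$
with $w(0)=\sqrt{u_0}$ and $\|w(t)\|_2=1$, such that $w(t)\in H^4(\T^d)$ and
\begin{equation}\label{smooth}
  \|\Delta^2w(t)\|_2+\Big\|\frac{(\Delta w(t))^2}{w(t)}\Big\|_2
  +\|\nabla w(t)^{1/4}\|_8^4\le\frac Ct\quad\mbox{for all }t>0,
\end{equation}
and such that \eqref{eqw} holds almost everywhere. In particular,
$\|w_t(t)\|_2\le C/t$ for almost every $t$.
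\end{theorem}

We use the implicit Euler scheme for \eqref{eqw}, as in \cite{MSS26}. In order
to apply Theorem \ref{ineq}, we need its iterates to be smooth and strictly
positive.

\begin{lemma}\label{resolvent}
For every $\tau>0$ and every smooth positive $g$, the equation
$w+\tau A(w)=g$ has a smooth positive solution.
\end{lemma}

\begin{proof}
Let $g_\sigma=1-\sigma+\sigma g$. Consider the set of $\sigma\in[0,1]$ for
which $w+\tau A(w)=g_\sigma$ has a smooth positive solution. It contains $0$,
with $w=1$. The linearization at a solution,
$$
  h\mapsto h+\tau(\Delta^2h-2V_w\Delta h+V_w^2h),
$$
is a Fredholm operator of index zero from $C^{4,1/2}$ to $C^{0,1/2}$. Its
quadratic form is $\|h\|_2^2+\tau\|\Delta h-V_wh\|_2^2$, so it is invertible.
By the implicit function theorem and elliptic regularity, the set is open. It
is closed if solutions are bounded away from zero and bounded in every $C^k$,
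uniformly in $\sigma$. We prove these bounds, with constants that may depend
on $\tau$ and $g$.

Since $\int wA(w)dx=0$ and $\int A(w)dx\le0$, we have $\|w\|_2\le C$ and
$\int w\,dx\ge1/C$. We keep the notation of section \ref{sec-in} and set
$\omega=1+\max\ell-\min\ell$. The equation reads
\begin{equation}\label{LV}
  \Lw V=\frac1\tau\Big(\frac{g_\sigma}w-1\Big).
\end{equation}
At a maximum point of $V+\ell$, \eqref{ident} and \eqref{LV} give
$0\ge\Lw(V+\ell)\ge V-1/\tau$. Hence $V\le\Lambda:=1/\tau+\omega$ everywhere,
that is, $(\Delta-\Lambda)w\le0$. It follows that $e^{s(\Delta-\Lambda)}w$ is
non-increasing in $s$. For $0<s\le1$, the periodic heat kernel is at least
$(4\pi)^{-d/2}e^{-d/(4s)}$. Taking $s=\Lambda^{-1/2}$, we find
\begin{equation}\label{lower}
  w\ge(4\pi)^{-d/2}e^{-\Lambda s-d/(4s)}\int w\,dx\ge e^{-C\sqrt\omega}.
\end{equation}
Now \eqref{LV} shows that $|\Lw V|\le e^{C\sqrt\omega}$. Theorem \ref{ineq}
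with $q=d+1$ gives
$$
  \int|\nabla w^{1/(2q)}|^{4q}dx=(2q)^{-4q}\av{Q^{2q}}\le e^{C\sqrt\omega}.
$$
As $4q>d$ and $\min w\le C$, Morrey's inequality implies
$w\le e^{C\sqrt\omega}$. Combined with \eqref{lower}, this means
$\omega\le C\sqrt\omega$. So $\omega\le C$, and $1/C\le w\le C$.

Therefore $A(w)$ is bounded. By Theorem \ref{ineq}, $V$ and
$\Delta^2w=A(w)+wV^2$ are bounded in $L^r$ for every $r<\infty$. Thus $w$ is
bounded in $W^{4,r}$, and then in every $C^k$ by Schauder estimates.
\end{proof}

Given a smooth positive $w_0$ with $\|w_0\|_2=1$, we can now define smooth
positive functions $w_k$ by
\begin{equation}\label{semi}
  w_k+\tau A(w_k)=w_{k-1},\quad k\ge1.
\end{equation}
The next lemma contains the smoothing effect. Its proof follows the pattern of
Nash's argument for the heat equation: the dissipation of $\|A(w)\|_2^2$ is
bounded below by a higher power of this quantity.

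\begin{lemma}\label{discrete}
For all $k\ge1$ and all smooth positive $z$,
\begin{equation}\label{est}
  \|w_k\|_2\le1,\qquad\|A(w_k)\|_2\le\frac C{k\tau},\qquad
  \|w_k-z\|_2\le\|w_0-z\|_2+k\tau\|A(z)\|_2.
\end{equation}
\end{lemma}

\begin{proof}
Set $F_k=\|A(w_k)\|_2$. Since $w_k$ and $A(w_k)$ are orthogonal, \eqref{semi}
gives $\|w_k\|_2^2+\tau^2F_k^2=\|w_{k-1}\|_2^2$. Hence $\|w_k\|_2\le1$ and
$\tau F_k\le1$ for $k\ge1$. Testing \eqref{semi} with $w_k-z$ and using
\eqref{mono}, we get $\|w_k-z\|_2\le\|w_{k-1}-z\|_2+\tau\|A(z)\|_2$. This
proves the last bound in \eqref{est}.

Let $V_k=V_{w_k}$ and $D_k=\int w_kw_{k-1}(V_k-V_{k-1})^2dx$. By \eqref{mono}
and \eqref{semi},
\begin{equation}\label{upperD}
  D_k=\tau\int\big(A(w_{k-1})-A(w_k)\big)A(w_k)\,dx\le\tau F_k(F_{k-1}-F_k).
\end{equation}
On the other hand, by \eqref{semi}, \eqref{pair} and \eqref{main},
\begin{align*}
  \tau F_k^2&=\int w_{k-1}A(w_k)\,dx=\int w_kw_{k-1}V_k(V_{k-1}-V_k)\,dx\\
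  &\le\big(D_k\,\|w_{k-1}\|_2\,\|w_kV_k^2\|_2\big)^{1/2}\le(CD_kF_k)^{1/2}.
\end{align*}
So $D_k\ge c\tau^2F_k^3$ with $c=c(d)>0$. By \eqref{upperD}, the numbers
$\phi_k=\tau F_k$ satisfy $\phi_k+c\phi_k^2\le\phi_{k-1}$. If $\phi_k=0$ there
is nothing to prove. Otherwise $0<\phi_i\le1$ for $1\le i\le k$, and
$$
  \frac1{\phi_{i-1}}\le\frac1{\phi_i}-\frac c{1+c\phi_i}
  \le\frac1{\phi_i}-\frac c{1+c},\quad2\le i\le k.
$$
Summing, and using $\phi_1\le1$, we obtain $1/\phi_k\ge kc/(1+c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Choose steps $\tau_m\to0$ and smooth positive initial values of norm one that
converge to $\sqrt{u_0}$ in $L^2$. Let $w^m$ be the piecewise constant
interpolant of the solution of \eqref{semi}, equal to $w_k$ on
$((k-1)\tau_m,k\tau_m]$. Let $\hat w^m$ be the piecewise linear interpolant.
Then $\hat w^m_t+A(w^m)=0$. By \eqref{est} and \eqref{main}, $w^m$ satisfies
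\eqref{smooth}, and
$$
  \|\hat w^m_t(t)\|_2\le C/t,\qquad\|w^m(t)-\hat w^m(t)\|_2\le C\tau_m/t.
$$
On a compact subinterval of $(0,\infty)$, the functions $\hat w^m$ are
therefore bounded in $H^4$ and uniformly Lipschitz in $L^2$, for large $m$. By
the Arzel\`a--Ascoli theorem and interpolation, along a subsequence both
interpolants converge in $H^2$, locally uniformly in $t>0$, to a function
$w\ge0$. The bounds \eqref{smooth} and $\|w_t\|_2\le C/t$ pass to the limit by
weak lower semicontinuity and Fatou's lemma.

Along a further subsequence, $w^m$ and $\Delta w^m$ converge almost
everywhere, and $(\Delta w^m)^2/w^m$ converges weakly in
$L^2_{\rm loc}(\T^d\times(0,\infty))$ to some $\nu$. Then
$w_t+\Delta^2w=\nu$. On $\{w>0\}$, pointwise convergence shows that
$\nu=(\Delta w)^2/w$. On $\{w=0\}$, both $w_t$ and $\Delta^2w$ vanish almost
everywhere, so $\nu=0$. This proves \eqref{eqw}.

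The last bound in \eqref{est} gives
$\|w(t)-z\|_2\le\|\sqrt{u_0}-z\|_2+t\|A(z)\|_2$ for all smooth positive $z$.
By density, $w(t)\to\sqrt{u_0}$ in $L^2$ as $t\to0$. Finally, multiplying
\eqref{eqw} by $w$ shows that $\|w(t)\|_2$ is constant.
\end{proof}


\section{Uniqueness of solutions}\label{sec-un}

We check that the solution just constructed is the only one in a wide class,
so that our regularity results do not depend on the scheme. The argument goes
back to \cite{JuPi00,DGJ06,Fis13}, and the use of a one-sided formulation with
conserved mass is taken from \cite{MSS26}. We include the short proof for
completeness.

Call $z^2$ a {\em weak solution} if $z\ge0$ belongs to
$C^0([0,\infty);L^2)\cap L^2_{\rm loc}((0,\infty);H^2)$, the norm $\|z(t)\|_2$
is constant, and
\begin{equation}\label{weak}
  \iint\big(-z\varphi_t+\Delta z\,\Delta\varphi\big)\,dxdt
  \ge\iint\frac{(\Delta z)^2}{z}\,\varphi\,dxdt
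\end{equation}
for all non-negative $\varphi\in C_c^\infty(\T^d\times(0,\infty))$. If $w$ is
given by Theorem \ref{existence}, then $w^2$ is a weak solution.

\begin{theorem}\label{unique}
Let $w$ be as in Theorem \ref{existence}, and let $z^2$ be a weak solution.
Then $\|w(t)-z(t)\|_2$ is non-increasing. In particular, $u=w^2$ is the only
weak solution with initial datum $u_0$.
\end{theorem}

\begin{proof}
Let $0\le\chi\in C_c^\infty(0,\infty)$, and take for $\varphi$ in \eqref{weak}
a mollification of $\chi w$. We pass to the limit, using Fatou's lemma on the
right-hand side, and then insert \eqref{eqw}. This gives
$$
  -\iint\chi'\,wz\,dxdt\ge\iint\chi\left(\frac{z(\Delta w)^2}{w}
  -2\Delta w\,\Delta z+\frac{w(\Delta z)^2}{z}\right)dxdt.
$$
The bracket equals $wz(V_w-V_z)^2$ on $\{wz>0\}$ and vanishes almost
everywhere on $\{wz=0\}$. So $\int wz\,dx$ is non-decreasing. Since the norms
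of $w$ and $z$ are constant, the claim follows.
\end{proof}

The same proof works on a finite time interval. Hence $u$ agrees with any
smooth positive solution for as long as the latter exists. For $d\le3$,
Fischer \cite{Fis13} derived the equation for the square root in his
uniqueness class, which contains the solutions of \cite{JuMa08}. The results
below therefore apply to these solutions as well.


\section{Classical regularity of the solutions}\label{sec-cl}

From now on, $u=w^2$ is the solution given by Theorems \ref{existence} and
\ref{unique}. We define the matrix $P$ by $P=uD^2\log u$ where $u>0$, and
$P=0$ where $u=0$.

\begin{theorem}\label{classical}
Let $u_0\ge0$ satisfy $\int u_0\,dx=1$.

{\rm(i)} If $d\le7$, then $u$ is continuous on $\T^d\times(0,\infty)$ and
$C^\infty$ on $\{u>0\}$. For all $\delta>0$, $\alpha\in\R$ and integers
$j,k\ge0$, there is $C=C(d,\delta,\alpha,j,k)$ such that
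\begin{equation}\label{deriv}
  u\le C,\qquad|\partial_t^jD^ku^\alpha|\le C\,u^{\alpha-\frac{k+4j}{8-d}}
  \qquad\mbox{in }\{u>0,\ t\ge\delta\}.
\end{equation}

{\rm(ii)} If $d\le3$, then $u$ is a classical solution. More precisely, the
derivatives $u_t$, $D^ku$ for $k\le7-d$, and $D^kP$ for $k\le2$ exist and are
continuous on $\T^d\times(0,\infty)$. They vanish on $\{u=0\}$, and
$$
  u_t+\sum_{i,j=1}^d\partial^2_{ij}P_{ij}=0
  \quad\mbox{at every point of }\T^d\times(0,\infty).
$$
\end{theorem}

The idea is to attach to each point of $\{u>0\}$ a parabolic cylinder of
radius comparable to $u^{1/(8-d)}$. On this cylinder $u$ is almost constant,
and the equation is no longer singular. In the rest of this section $d\le7$
and
$$
  \theta=1-\frac d8\in(0,1).
$$

\begin{lemma}\label{holder}
For every $\delta>0$ there is $C=C(d,\delta)$ such that $w\le C$ for
$t\ge\delta$, and
\begin{equation}\label{hol}
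  |w^{1/4}(x,t)-w^{1/4}(x',t')|\le C\big(|x-x'|+|t-t'|^{1/4}\big)^\theta
\end{equation}
for all $x,x'\in\T^d$ and $t,t'\ge\delta$.
\end{lemma}

\begin{proof}
The bound on $w$ follows from \eqref{smooth} and the embedding
$H^4\subset C^0$. For $t=t'$, \eqref{hol} is Morrey's inequality for
$w^{1/4}\in W^{1,8}$. It remains to consider $x=x'$, and we may assume that
$0<r:=|t-t'|^{1/4}\le1/2$. Since $\|w(t)-w(t')\|_2\le Cr^4$, there is a point
$\xi\in B_r(x)$ such that
$$
  |w(\xi,t)-w(\xi,t')|\le Cr^{4-d/2}=Cr^{4\theta}.
$$
Hence $|w^{1/4}(\xi,t)-w^{1/4}(\xi,t')|\le Cr^\theta$. We conclude by applying
the spatial estimate at the times $t$ and $t'$.
\end{proof}

\begin{lemma}\label{interior}
Let $z$ solve $z_t+\Delta^2z=(\Delta z)^2/z$ almost everywhere in
${\cal Q}=B_1\times(-1,1)$. Assume that $1/2\le z\le2$ and
$$
  \sup_{|t|<1}\|z(t)\|_{C^\theta(B_1)}+\|z_t\|_{L^2({\cal Q})}
  +\|D^4z\|_{L^2({\cal Q})}\le K.
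$$
Then $z$ is smooth near the origin, and
$|\partial_t^jD^kz(0,0)|\le C(d,K,j,k)$.
\end{lemma}

\begin{proof}
Let $\kappa=(4-\theta)/(2-\theta)$, and note that $\kappa>2$. Nirenberg's
interpolation inequality with a H\"older norm \cite{Nir66} states that, for a
ball $B$ and $1<s<\infty$,
$$
  \|D^2f\|_{L^{\kappa s}(B)}^\kappa\le
  C\big(\|D^4f\|_{L^s(B)}+\|f\|_{C^\theta(B)}\big)\|f\|_{C^\theta(B)}^{\kappa-1}.
$$
We apply it to $z(t)$, raise it to the power $s$ and integrate in time. Thus a
bound for $D^4z$ in $L^s$ of a cylinder gives a bound for $(\Delta z)^2/z$ in
$L^{\kappa s/2}$ of that cylinder. The interior $L^p$ estimates for
$\partial_t+\Delta^2$ (see \cite{Sol65}) then bound $z_t$ and $D^4z$ in
$L^{\kappa s/2}$ of a smaller concentric cylinder.

Starting from $s=2$, we reach an exponent $s>d+4$ in finitely many steps. By
the parabolic Sobolev embedding, $z$ and $D^2z$ are then H\"older continuous
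in $(x,t)$, and so is $(\Delta z)^2/z$. Repeated use of the interior Schauder
estimates \cite{Sol65} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
(i) Continuity and boundedness are contained in Lemma \ref{holder}, which we
use with $\delta/2$ in place of $\delta$. Let $t_0\ge\delta$ and
$a=w(x_0,t_0)>0$. Define
$$
  r=\eps\,a^{1/(4\theta)}=\eps\,u(x_0,t_0)^{1/(8-d)},\qquad
  z(y,s)=\frac1a\,w(x_0+ry,t_0+r^4s).
$$
Since $a\le C$, we have $r\le1/2$ and $r^4\le\delta/2$ if
$\eps=\eps(d,\delta)$ is small. Then $z$ solves the equation of Lemma
\ref{interior} in $\cal Q$, and $z(0,0)=1$.

By \eqref{hol}, the parabolic $\theta$-H\"older seminorm of $z^{1/4}$ is at
most $Ca^{-1/4}r^\theta=C\eps^\theta$. We decrease $\eps$ so that
$1/2\le z\le2$. Then $z(s)$ is bounded in $C^\theta(B_1)$. Moreover,
$\|D^4w\|_2=\|\Delta^2w\|_2$ on the torus, so Theorem \ref{existence} gives
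$$
  \|z_s\|_{L^2({\cal Q})}+\|D^4z\|_{L^2({\cal Q})}
  \le Ca^{-1}r^{4-d/2}=C\eps^{4\theta}.
$$
Thus Lemma \ref{interior} applies with $K=K(d,\delta)$. It bounds all
derivatives of $z$ at the origin, and hence those of $z^{2\alpha}$. In the
original variables this reads
$|\partial_t^jD^ku^\alpha(x_0,t_0)|\le Ca^{2\alpha}r^{-k-4j}$, which is
\eqref{deriv}.

(ii) On $\{u>0\}$, the function $w$ is a smooth solution of \eqref{eqw}, so
the equation for $u$ holds by \eqref{forms}. On this set
$P=D^2u-4\nabla\sqrt u\otimes\nabla\sqrt u$. Therefore \eqref{deriv}, with
$\alpha=1$ and $\alpha=1/2$, gives
\begin{equation}\label{flat}
  |u_t|\le Cu^{1-\frac4{8-d}},\qquad|D^ku|\le Cu^{1-\frac k{8-d}},\qquad
  |D^kP|\le Cu^{1-\frac{k+2}{8-d}}
\end{equation}
for $t\ge\delta$. If $d\le3$, the exponents are positive for all the
derivatives listed in (ii). As $u$ is continuous, these derivatives become
continuous on $\T^d\times(0,\infty)$ when they are extended by zero.

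To see that the extensions are derivatives, let $f$ and $g$ be continuous
functions of one variable that vanish outside an open set $O$ and satisfy
$f'=g$ in $O$. If $\xi\notin O$ and $\eta\in O$, the mean value theorem on the
component of $O$ containing $\eta$ gives
$|f(\eta)|\le|\eta-\xi|\max_{[\xi,\eta]}|g|$. Hence $f'(\xi)=0=g(\xi)$. We
apply this on lines parallel to the coordinate axes, one derivative at a time.
Finally, both terms of the equation vanish on $\{u=0\}$, so it holds there
too.
\end{proof}

\begin{remark}\rm
(a) If $d\le7$ and $u(x_0,t_0)=0$ with $t_0>0$, then \eqref{hol} shows that
$$
  u(x,t)\le C\big(|x-x_0|+|t-t_0|^{1/4}\big)^{8-d}\quad\mbox{for }t\ge t_0/2.
$$
On the circle, a solution can therefore touch zero only to order at least
seven.

(b) For $d\le3$, the entropy identity
$$
  \frac d{dt}\int u\log u\,dx+\int_{\{u>0\}}u\,|D^2\log u|^2dx=0
$$
holds for every $t>0$. To see this, test the equation with $\log(u+\eps)$. By
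\eqref{flat}, $|P|\,|D^2\log(u+\eps)|\le Cu^{1-4/(8-d)}$ uniformly in $\eps$,
so dominated convergence applies. The limiting dissipation is continuous in
$t$ by the same bound.
\end{remark}


\section{Exponential time decay of the solutions}\label{sec-lo}

The preceding estimates turn the entropy decay of \cite{DGJ06,JuMa08} into
decay of all derivatives, uniformly in the initial datum.

\begin{theorem}\label{longtime}
Let $d\le7$ and $\lambda=16\pi^4$. There are constants $T=T(d)$ and
$C_k=C(d,k)$ such that, for every $u_0\ge0$ with $\int u_0\,dx=1$, the
solution is smooth and strictly positive for $t\ge T$, and
$$
  \|u(\cdot,t)-1\|_{C^k(\T^d)}\le C_ke^{-\lambda t}
  \quad\mbox{for all }t\ge T,\ k\ge0.
$$
\end{theorem}

\begin{proof}
Let $\bar w=\int w\,dx$ and $z=w-\bar w$. By \eqref{smooth},
$\|z\|_\infty\le C\|\Delta^2w\|_2\le C/t$. Since $\bar w^2+\|z\|_2^2=1$, we
also have $0\le1-\bar w\le\|z\|_2^2$. So $1/2\le w\le2$ for $t\ge T$, if $T$
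is large. By \eqref{deriv}, all derivatives of $w$ are then bounded for
$t\ge T$, independently of $u_0$.

After increasing $T$, Poincar\'e's inequality gives
$$
  \frac12\frac d{dt}\|z\|_2^2=-\|\Delta z\|_2^2+\int\frac zw(\Delta z)^2dx
  \le-\lambda\Big(1-\frac Ct\Big)\|z\|_2^2,\quad t\ge T.
$$
Hence $\|z\|_2\le Ct^Ce^{-\lambda t}$. Interpolation with the bounds on higher
derivatives yields $\|z\|_{H^k}\le C_ke^{-3\lambda t/4}$ for every $k$.
Consequently $f=(\Delta z)^2/w$ satisfies
$\|f\|_{H^k}\le C_ke^{-3\lambda t/2}$. Now $z_t+\Delta^2z=f-\int f\,dx$, and
$e^{-t\Delta^2}$ has norm $e^{-\lambda t}$ on the functions in $H^k$ of mean
zero. Duhamel's formula gives $\|z\|_{H^k}\le C_ke^{-\lambda t}$. The theorem
follows by Sobolev embedding, since $u=(\bar w+z)^2$ and
$|1-\bar w|\le\|z\|_2^2$.
\end{proof}

\begin{remark}\rm
The rate $\lambda$ is the spectral gap of the linearized equation. The
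relative entropy is quadratic near $u=1$, so $\lambda$ corresponds to the
entropy decay rate $2\lambda=32\pi^4$ of \cite{DGJ06}.
\end{remark}


\end{document}
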